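# Gel'fand's inverse problem on Alexandrov spaces: Carleman estimates for metrics of bounded variation and unique continuation in optimal time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Alexandrov space with curvature bounded below, of any finite dimension, is determined up to isometry by its heat kernel on any nonempty open set. The determination is stable in the non-collapsed class. The main tool is a Carleman estimate for wave operators whose Christoffel symbols are measures dominated by the Hessian of a convex function.

**Contents.** 1. Introduction. 2. Framework. 3. Estimates on an ellipsoid. 4. Proof of the Carleman estimate. 5. Optimal time and the inverse problem. 6. Appendix.

## 1. Introduction

### 1.1. Gel'fand's problem

Gel'fand's problem, in its interior form, asks whether a compact space is determined by the restriction of its heat kernel to an open subset. For smooth Riemannian manifolds the answer is positive. The proof combines the boundary control method of Belishev and Kurylev [BK] with Tataru's unique continuation theorem [T]. That theorem gives the optimal time, and so improves on an earlier theorem of Robbiano [R].

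Stability under geometric bounds leads to the same question on limit spaces. Anderson, Katsuda, Kurylev, Lassas and Taylor [AKKLT] treated two-sided Ricci bounds with a bound on the injectivity radius. Kurylev, Lassas, Lu and Yamaguchi [KLLY] treated collapse under two-sided sectional curvature bounds. Kirpichnikova and Kurylev [KK] considered Riemannian polyhedra.

The closest result is due to Honda and Lu [HL]. They solve the problem on RCD spaces whose metric, on the regular set, is smooth enough for Tataru's theorem to apply. This covers non-collapsed limits with two-sided Ricci bounds.

### 1.2. One-sided curvature bounds

If only a lower bound on the sectional curvature is imposed, the limits are Alexandrov spaces. Their singular points may be dense [OS], and their metric tensor is only of bounded variation [Pe, AB]. There may thus be no open set on which the classical Carleman estimates apply. For general coefficients, unique continuation already fails just below Lipschitz regularity [Pl]. In dimension two, Deng and Zhao [DZ] obtained weak unique continuation for the heat equation by means of isothermal coordinates.

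We solve Gel'fand's problem on all compact Alexandrov spaces of finite dimension, with no further regularity assumption.

Several ingredients come from earlier work.

- Weights whose gradient jumps where the coefficients jump were used for a smooth interface by Le Rousseau and Robbiano [LR] and by Le Rousseau and Lerner [LL].
- The selection of a linear weight for which the solution concentrates goes back to Wolff [W]; see also [KT].
- Our local norms are of Hörmander's type [H], with the exponents $\pm1/2$ of Haberman and Tataru [HT].
- The exponential family of Section 2.3 is the one behind the entropic barrier [BE].
- Gaussian regularization in time comes from [R, T], and propagation along shortest paths of regular points from [HL].
- The algebraic form of the boundary control method used in Section 5 is close to [BD].

### 1.3. Notation and statement of the main results

An Alexandrov space $(X,d)$ is here a compact length space of dimension $2\le n<\infty$ with curvature bounded below. It may have a boundary. It carries the measure $\mathcal H^n$. The form $\mathcal E(f,f)=\int|\nabla f|^2$ on $H^1(X)$ defines the Laplacian $\Delta$ and the heat kernel $H_t$.

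**Theorem 1.1.** *Let $X,X'$ be Alexandrov spaces, and let $\iota:\omega\to\omega'$ be a homeomorphism between nonempty open subsets of $X$ and $X'$. Assume that*
$$H_t(x,y)=H'_t(\iota x,\iota y),\qquad x,y\in\omega,\quad 0<t<1 .$$
*Then $\iota$ extends to an isometry of $X$ onto $X'$.*

**Corollary 1.2.** *Given $n$ and $D,v,R,\varepsilon>0$, there is $\delta>0$ with the following property. Let $X,X'$ have dimension $n$, curvature $\ge-1$, diameter $\le D$ and volume $\ge v$. Let $\iota:B(p,R)\to B(p',R)$ be a $\delta$-Gromov–Hausdorff approximation with $\iota p=p'$ and*
$$|H_t(x,y)-H'_t(\iota x,\iota y)|\le\delta,\qquad x,y\in B(p,R),\quad\delta\le t\le1 .$$
*Then $d_{GH}(X,X')\le\varepsilon$.*

The corollary applies in particular to smooth manifolds, with no upper curvature bound. Its proof is by compactness and gives no explicit $\delta$. Both statements follow from the next theorem, in which the time is optimal by finite speed of propagation.

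**Theorem 1.3.** *Let $u\in H^1_{\rm loc}((-T,T)\times X)$ solve $\partial_t^2u=\Delta u$. Assume that $u$ vanishes on $(-T,T)\times\omega$, with $\omega\subset X$ open and nonempty. Then $u=0$ almost everywhere in $\{d(x,\omega)<T-|t|\}$.*

We now state the local result. For a bounded measurable field $g$ of symmetric matrices on a convex open subset of $\mathbb R^n$, the Christoffel symbols of the first kind are the distributions
$$\Gamma_c(\xi,\xi')=\tfrac12\big(\partial_\xi g(\xi',c)+\partial_{\xi'}g(\xi,c)-\partial_cg(\xi,\xi')\big).$$

**Definition 1.4.** A convex function $\Phi$ *controls* $g$ if, in the sense of distributions,
$$\pm\Gamma_c(\xi,\xi)\le|c|\,\Phi''(\xi,\xi),\qquad c,\xi\in\mathbb R^n. \tag{1.1}$$
If moreover $|g-I|\le\delta$ and $|\nabla\Phi|\le\delta$, we call $(g,\Phi)$ a *$\delta$-pair*.

This notion is preserved by mollification and by the scaling $(g(\lambda\,\cdot),\lambda^{-1}\Phi(\lambda\,\cdot))$.

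We write $z=(t,x)\in\mathbb R^m$ with $m=n+1$, and $e_0=(1,0,\dots,0)$. With $D=-i\nabla_z$, we set
$$G=-dt^2+g(x),\qquad\gamma=\sqrt{\det g},\qquad L=D\cdot\gamma G^{-1}D=\gamma(\partial_t^2-\Delta_g).$$

**Theorem 1.5.** *For $0<\kappa<1$ there is $\delta=\delta(n,\kappa)>0$ such that the following holds for every $\delta$-pair. Let $u\in H^1$ solve $Lu=0$ near $z_0$. Let $S$ be a $C^1$ function such that, at $z_0$,*
$$S=0,\qquad\nabla_xS\neq0,\qquad|\partial_tS|\le\kappa|\nabla_xS|.$$
*If $u=0$ in $\{S>0\}$ near $z_0$, then $u=0$ near $z_0$.*

### 1.4. Sketch of the proof

**Step 1: control of the metric.** Near a regular point of $X$, distance coordinates give a $\delta$-pair with $\delta$ as small as we wish.

**Step 2: the weight.** We add a large multiple of $\Phi$ to a classical weight. The weighted solution is then cut by log-concave windows adapted to this nonsmooth function. Each window lives on an ellipsoid, which may be very eccentric.

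**Step 3: freezing.** On such an ellipsoid, (1.1) bounds the oscillation of the symbol by a small multiple of the gain in Hörmander's inequality for constant coefficients.

**Step 4: selection.** We do not sum the local estimates. We use only one window, chosen to have almost maximal norm. For that window the cut-off errors are exponentially small.

### 1.5. Explaining the control condition

A Lipschitz metric is controlled by $C|x|^2$. For the metric induced on the graph of a map $F$, one has $\Gamma_c(\xi,\xi)=\partial_cF\cdot F''(\xi,\xi)$. So (1.1) is natural when the components of $F$ are differences of convex functions.

The condition is stronger than bounded variation. It allows $g$ to jump across a smooth hypersurface only if both sides induce the same metric on it. Its main consequence is that $g(\xi,\xi)$ varies little on an ellipsoid where $\Phi$ is nearly affine, when $\xi$ is a long direction of that ellipsoid. These are the directions in which the Carleman gain is weak.

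## 2. Framework

Unless otherwise stated, $c$ and $C$ depend only on $n$. The exponent $N$ may also depend on $\kappa$, and may change from line to line. We write $B_r$ for the ball of radius $r$ centered at $0$, and $\|\cdot\|$ for the $L^2$ norm or the operator norm.

### 2.1. Presentation

Let $\nu=(\nu_0,\nu')$ with $|\nu'|=1$ and $|\nu_0|\le\kappa$. Set $\psi=\nu\cdot z$ and
$$\varphi=\psi+\tfrac\mu2\psi^2+|z|^2+\Lambda\Phi(x),\qquad\phi=\varphi-2|z|^2 .$$
The function $\varphi$ is convex, and $\phi$ is the Carleman weight.

**Proposition 2.1.** *There exist $\Lambda,\mu\ge1$ and $r,\delta_0,N,\tau_1>0$, depending only on $n$ and $\kappa$, with $(\mu+2)r\le1-\kappa$, such that the following holds. Put $s=r^2/48$. For every $\delta_0$-pair on $\mathbb R^n$, every $\tau\ge\tau_1$ and every $W$ with $e^{s|D_t|}W\in H^1(\mathbb R^m)$,*
$$\|W\|_{L^2(B_r)}\le\tau^N\Big(\|e^{\tau\phi}Le^{-\tau\phi}W\|_{H^{-1}(B_1)}+\|W\|_{H^1(|z|>r)}+e^{-3s\tau}\|e^{s|D_t|}W\|_{H^1}\Big).\tag{2.1}$$

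The proof occupies Sections 3 and 4.

*Proof that Proposition 2.1 implies Theorem 1.5.* After translation and scaling, we may assume that $z_0=0$, $\Phi(0)=0$, $Lu=0$ in $B_1$, and $u=0$ in $B_1\cap\{\psi>\delta\}$.

Let $\chi(x)$ be a cut-off supported in $\{|x|<1\}$ and equal to $1$ for $|x|\le1/2$. By the Leibniz rule,
$$\big(I+\chi(g-I),\ \ \chi\Phi+C\delta(\sqrt{1+|x|^2}-1)\big)$$
is a $C'\delta$-pair on $\mathbb R^n$. We use it in place of $(g,\Phi)$.

Let $u_0$ be the product of $u$ and a cut-off supported in $B_{r/2}$ and equal to $1$ on $B_{r/4}$. Then $Lu_0=f+\operatorname{div}F$, where $f,F\in L^2$ are supported in $\operatorname{supp}u_0\setminus B_{r/4}$. In $B_{r/2}$ we have $\mu|\psi|\le1$ and $|\partial_t\phi|\le1$. Hence, for $\delta$ small,
$$\phi\le s/2-|z|^2\quad\text{on }\operatorname{supp}u_0.\tag{2.2}$$

Let $u_\tau$ be the convolution of $u_0$ in time with $(\tau/2\pi s)^{1/2}e^{-\tau t^2/2s}$, and put $W=e^{\tau\phi}u_\tau$. This convolution commutes with $L$.

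The weight $\phi$ is quadratic in $t$, with $-2\le\partial_t^2\phi\le\mu\le1/(4s)$. For $(t',x)\in B_{r/2}$, $t\in\mathbb R$ and $|\sigma|\le s$, it follows that
$$\operatorname{Re}\Big(\phi(t+i\sigma,x)-\frac{(t+i\sigma-t')^2}{2s}\Big)\le\phi(t',x)+2s-\frac{(t-t')^2}{8s}.$$
We combine this with (2.2) and Young's inequality. Up to a constant and a power of $\tau$, the three terms on the right of (2.1) are bounded respectively by
$$e^{\tau(5s/2-r^2/16)},\qquad e^{\tau(5s/2-r^2/(64s))},\qquad e^{\tau(5s/2-3s)}.$$
For the second term we used $|t-t'|\ge r/2$. Each of these quantities is at most $e^{-s\tau/2}$.

Since $\phi\ge-s/4$ in a neighborhood of $0$, we get $u_\tau\to0$ in $L^2$ there as $\tau\to\infty$. As $u_\tau\to u_0$, the theorem follows. ∎

### 2.2. Description in distance coordinates

A point of $X$ is *regular* if its tangent cone is Euclidean.

**Lemma 2.2.** *Let $p\in X$ be regular and $\delta>0$. There is a $(1+\delta)$-bi-Lipschitz chart from a neighborhood of $p$ onto a ball, in which the metric tensor $g$ belongs to a $\delta$-pair.*

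See Section 6.2.1 for the proof. In such a chart the wave equation reads $Lu=0$.

### 2.3. Choice of the windows

Assume that $(g,\Phi)$ is a smooth $\delta$-pair on $\mathbb R^n$, and let $M\ge1$. For $K\in\mathbb R^m$, let $f_K$ be the probability density proportional to
$$\exp\big((K\cdot z-\tau\varphi(z))/M\big).$$
Let $z_K$ be its barycenter and $\Sigma_K$ its covariance matrix. With the constant $c_0$ of (6.1), we set
$$T_K=\tfrac{c_0}{8}\Sigma_K^{1/2},\qquad E_K=T_KB_1,\qquad k_K=K-4\tau z_K .$$
The windows are the functions $f_K^M$.

**Lemma 2.3.** *Assume that $\Lambda\delta\le c$, and that $\tau$ is large in terms of $M$ and $\mu$. Then, for all $K$:*

1. *$0\le\Phi-\ell\le CM/(\Lambda\tau)$ on $z_K+8E_K$, for some affine function $\ell$.*
2. *$\|T_K\|^2+\mu|T_K\nu|^2\le CM/\tau$.*
3. *$\|T_K^{-1}\|\le\tau$ and $|T_K^{-1}e_0|^2\le C\mu\tau$.*
4. *$|k_K/\tau-\nu|\le C\mu|z_K|+\Lambda\delta$.*
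5. *The maximum of $f_K$ is at least $1$, and is attained within $C\|T_K\|$ of $z_K$. For an exponent $N$ depending only on $n$ and $M$,*
$$f_K^M+|\nabla f_K^M|\le\tau^Ne^{-\tau|z-z_K|^2/4}.$$
6. *Let $|a|\le c$, $K'=K+MT_K^{-1}a$ and $y=T_K^{-1}(z-z_K)$. Then $f_{K'}=e^{a\cdot y}f_K/I_a$ with $I_a\le e^{C|a|^2}$. Moreover $z_{K'}\in z_K+E_K$ and $C^{-1}T_K^2\le T_{K'}^2\le CT_K^2$.*

See Section 6.2.2 for the proof.

## 3. Estimates on an ellipsoid

In this section $g$ and $\Phi$ are smooth, $\Phi$ controls $g$, and $1/2\le g\le2$. We fix a positive definite matrix $T$, a vector $k\in\mathbb R^m$, a smooth real vector field $\beta$, and $0<\eta\le1$. We set
$$E=TB_1,\qquad\rho=\|T^{-1}\|^{-1},\qquad Q=G(0)^{-1},\qquad A=\gamma G^{-1}/\gamma(0),$$
$$Z=D+ik,\qquad P=Z\cdot QZ,\qquad\mathcal P=(Z+i\beta)\cdot A(Z+i\beta).$$
We assume that, for some affine function $\ell$,
$$\tau^{-1}\le\rho\le\|T\|\le1,\qquad|k|\le2\tau,\tag{3.1}$$
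$$\Theta:=(\tau/\eta)(\Phi-\ell)\ \text{ takes its values in }[0,1]\text{ on }8E,\tag{3.2}$$
$$|T^{-1}e_0|^2+\eta^{-1}\tau\sup_E|\beta|\le w_0:=|T^{-1}Qk| .\tag{3.3}$$

### 3.1. Preliminary estimates

With $\zeta=\xi+ik$, the symbol of $P$ is $p=Q\zeta\cdot\zeta$. We define
$$w(\xi)=|p|+|T^{-1}Q\zeta|+\rho^{-2}+(|\xi|-8\tau)_+^2,\qquad\|v\|_\pm=\|w^{\pm1/2}\hat v\| .$$
From (3.1) we get
$$w_0\le\min(w,C\tau^2),\qquad|\zeta|^2\le C(w+\tau^2),\qquad c\tau^{-2}\langle\xi\rangle^2\le w\le C\tau^2\langle\xi\rangle^2.\tag{3.4}$$

For $b\in\mathbb C^m$ we have $|Q\zeta\cdot b|\le|T^{-1}Q\zeta||Tb|$ and $|b|\le|Tb|/\rho$. Hence
$$\text{replacing $\zeta$ by $\zeta+b$ multiplies $w$ by at most }C(1+|Tb|)^2.\tag{3.5}$$
By Young's inequality, every Schwartz function $\theta$ therefore satisfies
$$\|\theta(T^{-1}z)v\|_\pm\le C\|v\|_\pm\sum_{|\alpha|\le m+2}\|\partial^\alpha\theta\|_{L^1}.\tag{3.6}$$

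**Lemma 3.1.** *Let $\tilde p=|p|+|T^{-1}Q\zeta|+\|T^{-1}QT^{-1}\|$. Then $\tilde p\le Cw$ everywhere, and $w\le C\tilde p$ where $|\xi_0|\le4\tau$. If $v\in H^1$ is supported in $E$, then*
$$\|\tilde p\,w^{-1/2}\hat v\|\le C\|Pv\|_-.$$

*Proof.* The bound $\tilde p\le Cw$ is clear. Since $Q+2e_0\otimes e_0\ge1/2$, assumption (3.3) gives
$$\tfrac12\rho^{-2}\le\|T^{-1}QT^{-1}\|+2|T^{-1}e_0|^2\le2\tilde p.$$
The real part of $p$ gives $|\xi|^2\le2|p|+3\xi_0^2+16\tau^2$. So $(|\xi|-8\tau)_+^2\le2|p|$ when $|\xi_0|\le4\tau$. This proves the second bound.

Fix a nonzero $\theta\in C_c^\infty(B_1)$. For $b\in\mathbb R^m$, the function with Fourier transform $\hat\theta(T(\xi-b))\hat v(\xi)$ is smooth and supported in $2E$. Hörmander's inequality (6.2), in the variable $T^{-1}z$, gives
$$\int\tilde p^2\,|\hat\theta(T(\xi-b))|^2|\hat v|^2d\xi\le C\int|p|^2\,|\hat\theta(T(\xi-b))|^2|\hat v|^2d\xi .$$
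Multiply by $w(b)^{-1}\det T$ and integrate in $b$. By (3.5), the resulting factor on each side is comparable to $w(\xi)^{-1}$. ∎

### 3.2. Oscillation of the metric

We write $h:H=\sum h_{ij}H_{ij}$.

**Lemma 3.2.** *We have $|\nabla G|\le C\Delta\Phi$. For $z\in E$, the matrix $h=G(z)-G(0)$ satisfies*
$$|h|\le\frac{C\eta}{\tau\rho},\qquad|h:H|\le\frac{C\eta}\tau|T^{-1}H|$$
*for all complex symmetric matrices $H$.*

*Proof.* Condition (1.1) also holds for $G$ on $\mathbb R^m$. Put $q=G(\xi,\xi)$. Then $\partial_bq=2\Gamma_\xi(\xi,b)$, and polarization gives
$$|\partial_bq|\le|\xi|\big(\Phi''(\xi,\xi)+\Phi''(b,b)\big).\tag{3.7}$$
This proves the first claim.

Take $\xi\in\partial E$ and $b=z$. By (3.2) and convexity, $|\partial_\xi\Theta|$ and $|\partial_b\Theta|$ are at most $1$ on $2E$. So $\Phi''(\xi,\xi)$ has integral at most $2\eta/\tau$ along each segment $y+[0,1]\xi$ contained in $2E$, parametrized by $[0,1]$. The same holds with $b$ in place of $\xi$.

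By (3.7), $q$ oscillates by at most $4|\xi|\eta/\tau$ on each of the segments $[0,1]\xi$ and $b+[0,1]\xi$. Integrating (3.7) over the parallelogram between them shows that the two mean values differ by at most $4|\xi|\eta/\tau$. By homogeneity,
$$|h(\xi,\xi)|\le12(\eta/\tau)|\xi|\,|T^{-1}\xi|\qquad\text{for all }\xi\in\mathbb R^m .$$
In an orthonormal eigenbasis of $T$, with eigenvalues $\rho_i$, polarization yields $|h_{ij}|\le C\eta/(\tau\min(\rho_i,\rho_j))$. Both bounds follow. ∎

We have $G^{-1}=Q-QhQ+QhG^{-1}hQ$. Lemma 3.2 therefore gives, on $E$,
$$|(G^{-1}-Q):H|\le C\eta\big(\tau^{-1}|T^{-1}QH|+(\tau\rho)^{-2}|H|\big),\qquad|G^{-1}-Q|+|A-Q|\le\frac{C\eta}{\tau\rho}.\tag{3.8}$$
Treating $|\xi|\le9\tau$ and $|\xi|\ge9\tau$ separately, we deduce that, on $E$,
$$|(G^{-1}-Q)\zeta\cdot\zeta|+|T^{-1}(G^{-1}-Q)\zeta|\le C\eta\,w.\tag{3.9}$$

### 3.3. The rough part of the operator

The derivatives of $A$ are bounded only by $\Delta\Phi$, which may concentrate. The next lemma handles this. Its gain of a small power makes the dyadic sums below converge.

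**Lemma 3.3.** *Let $\alpha=1/(4m+4)$ and $\lambda\ge\rho^{-2}$. If $v\in L^2$ and $\hat v$ is supported in $\{w\le\lambda\}$, then*
$$\int_E\Delta\Theta\,|v|^2\le C\lambda(\lambda\rho^2)^{-\alpha}\|v\|^2 .$$

See Section 6.2.3 for the proof.

Fix cut-offs $\chi_0,\chi_1,\chi_2\in C_c^\infty(B_1)$, evaluated at $T^{-1}z$. We take $\chi_0=1$ on $B_{1/2}$, and each of the other two equal to $1$ near the support of the previous one. Put $B=\chi_2(A-Q)$ and
$$\mathcal R=Z\cdot BZ+iZ\cdot\chi_2A\beta+i\chi_2\beta\cdot AZ-\chi_2\beta\cdot A\beta .$$
Then $\chi_1\mathcal P=\chi_1(P+\mathcal R)$.

**Lemma 3.4.** *For $v\in H^1$ we have $\|\mathcal Rv\|_-\le C\eta\|v\|_+$.*

*Proof.* We estimate the pairing of $\mathcal Rv$ with $v'\in H^1$. The adjoint $Z^*$ has symbol $\bar\zeta$, which gives the same weight $w$.

By (3.4), $\|v\|\le w_0^{-1/2}\|v\|_+$ and $\|Zv\|\le C\tau w_0^{-1/2}\|v\|_+$. So (3.3) gives the required bound for the three terms containing $\beta$.

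It remains to bound $I(v,v')=\int BZv\cdot\overline{Z^*v'}$. Let $\lambda_j=2^j\rho^{-2}$. Decompose $v=\sum_{j\ge1}v_j$, with $\hat v_j$ supported in $\{\lambda_{j-1}\le w<\lambda_j\}$, and do the same for $v'$. Call $j$ *low* if $\lambda_j\le\tau^2$, and *high* otherwise.

On the high pieces $|\zeta|^2\le Cw$. Since $|B|\le C\eta$, the total contribution of pairs of high indices is at most $C\eta\|v\|_+\|v'\|_+$.

By symmetry, it suffices to consider $j$ low and $l\ge j$. On the spectrum of $v_j$ we have $|\zeta|\le C\tau$. Integrating by parts,
$$I(v_j,v'_l)=\int\big(B:(Z\otimes Z)v_j-i\operatorname{div}B\cdot Zv_j\big)\overline{v'_l}.$$
Write $A-Q=(\gamma/\gamma(0)-1)Q+(\gamma/\gamma(0))(G^{-1}-Q)$. Then (3.8) gives
$$\|B:(Z\otimes Z)v_j\|\le C\eta\lambda_j\|v_j\|.$$
Lemma 3.2 and (3.8) also give
$$|\nabla B|\le C(\eta/\tau)(\Delta\Theta+\rho^{-2})\mathbf 1_E .$$
We apply the Cauchy–Schwarz inequality with weight $|\nabla B|$, and then Lemma 3.3 to $Zv_j$ and to $v'_l$. Altogether,
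$$|I(v_j,v'_l)|\le C\eta\big(2^{(j-l)/2}+2^{-\alpha(j+l)/2}\big)\|v_j\|_+\|v'_l\|_+ .$$
Schur's test completes the proof. ∎

### 3.4. The local estimate

Let $\Pi$ be the spectral projection onto $\{|\xi_0|>4\tau\}$.

**Proposition 3.5.** *If $\eta$ is small enough in terms of $n$, then for all $v\in H^1$,*
$$\|v\|_+\le C\big(\|\chi_1\mathcal Pv\|_-+\|(1-\chi_0)v\|_++\|\Pi v\|_+\big).$$

*Proof.* Lemma 3.1 gives
$$\|v\|_+\le C\|\tilde p\,w^{-1/2}\hat v\|+\|\Pi v\|_+\le C\|P\chi_0v\|_-+C\|(1-\chi_0)v\|_++\|\Pi v\|_+ .$$
Moreover,
$$P\chi_0v=\chi_1\mathcal Pv-\chi_1\mathcal Rv-\chi_1P(1-\chi_0)v.$$
Use (3.6), Lemma 3.4 and $|p|\le w$, and absorb the term $C\eta\|v\|_+$. ∎

## 4. Proof of the Carleman estimate

We may assume that $(g,\Phi)$ is smooth. Indeed, the constants will be uniform, and for fixed $W$ and $\tau$ the right-hand side of (2.1) converges under mollification of the pair.

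### 4.1. Choice of the parameters

The parameters are chosen in the order $\eta,M,\Lambda,\mu,r,\delta_0,\tau_1$.

We fix $\eta$ so that Proposition 3.5 holds and the right-hand side of (3.9) is at most $w/2$. The number $M$ is fixed in Section 4.2 and depends only on $n$.

Let $\mathcal K=\{K:|z_K|\le2r\}$. For $K\in\mathcal K$ we use Section 3 with the origin moved to $z_K$, and with
$$T=T_K,\qquad k=k_K,\qquad\beta=-4\tau(z-z_K).$$
Let us check its assumptions using Lemma 2.3. Item 1 gives (3.2) if $\Lambda=CM/\eta$. If $\mu r$ and $\Lambda\delta_0$ are small, items 2–4 give (3.1), together with
$$\nu\cdot Qk\ge\tau(1-\kappa^2)/2.$$
Since $\nu\cdot Qk\le|T\nu|\,w_0$, items 2 and 3 yield
$$w_0\ge c(1-\kappa^2)(\mu/M)^{1/2}\tau^{3/2},\qquad\tau\sup_{z_K+E_K}|\beta|\le CM^{1/2}\tau^{3/2},\qquad|T^{-1}e_0|^2\le C\mu\tau .$$
So (3.3) holds if $\mu$, and then $\tau$, are large enough.

We denote the corresponding weight by $w_K$ and the norm $\|\cdot\|_+$ by $\|\cdot\|_K$. We set
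$$v_K=f_K^MW,\qquad\mathcal N(K)=\|v_K\|_K .$$
The function $f_K^Me^{\tau\phi}$ is a constant multiple of $e^{K\cdot z-2\tau|z|^2}$. Hence
$$\gamma(z_K)\,\mathcal Pv_K=f_K^M\,e^{\tau\phi}Le^{-\tau\phi}W.\tag{4.1}$$

By item 5 and (3.4), $\mathcal N$ is bounded on $\mathcal K$. We choose $K\in\mathcal K$ such that
$$\mathcal N(K)\ge\tfrac12\sup_{\mathcal K}\mathcal N .$$

### 4.2. Concentration at the selected window

**Lemma 4.1.** *Let $\varepsilon>0$, and let $M$ be large in terms of $n$ and $\varepsilon$. If $|z_K|\le3r/2$, then*
$$\|(1-\chi_0)v_K\|_K\le\varepsilon\|v_K\|_K .$$

*Proof.* Let $a$ range over the $2m$ vectors of length $c_1$ along the coordinate axes, where $c_1$ is small. Put $K'=K+MT_K^{-1}a$. By items 2 and 6, $K'\in\mathcal K$ for large $\tau$.

We claim that $w_K\le CM^2w_{K'}$. We pass from one weight to the other in three steps.

- Replacing $G(z_K)^{-1}$ by $G(z_{K'})^{-1}$ costs a factor $2$, by (3.9).
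- We have $|T_K(k_{K'}-k_K)|\le M|a|+4\tau\|T_K\|^2\le CM$. By (3.5), replacing $k_K$ by $k_{K'}$ costs a factor $CM^2$.
- Replacing $T_K$ by $T_{K'}$ costs a factor $C$, by item 6.

This proves the claim. By the choice of $K$,
$$\|v_{K'}\|_K\le CM\,\mathcal N(K')\le2CM\|v_K\|_K .$$

In the variable $y=T_K^{-1}(z-z_K)$, write $1-\chi_0=\sum_a\theta_a$. We take $\theta_a$ smooth, with bounded derivatives, and supported in
$$\big\{|y|\ge1/2,\ \ a\cdot y\ge c_1|y|/(2\sqrt m)\big\}.$$
By item 6, $\theta_av_K=I_a^M\,(\theta_ae^{-Ma\cdot y})\,v_{K'}$. The function $\theta_ae^{-Ma\cdot y}$ is a Schwartz function, so (3.6) gives
$$\|\theta_av_K\|_K\le C(c_1)\,M^{m+3}\exp\Big(CMc_1^2-\frac{Mc_1}{8\sqrt m}\Big)\|v_K\|_K .$$
Choose $c_1$ so that the exponent is negative, and then $M$ large. ∎

We fix $M$ so that this term can be absorbed in Proposition 3.5.

### 4.3. End of the proof

Let $\mathcal S$ denote the sum in parentheses in (2.1). We first show that $\mathcal N(K)\le\tau^N\mathcal S$.

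Suppose that $|z_K|>3r/2$. Item 5 and (3.4) give
$$\mathcal N(K)\le\tau^N\big(\|W\|_{H^1(|z|>r)}+e^{-\tau r^2/16}\|W\|_{H^1}\big)\le\tau^N\mathcal S,$$
because $r^2/16=3s$.

Suppose now that $|z_K|\le3r/2$. Proposition 3.5 and Lemma 4.1 give
$$\mathcal N(K)\le C\big(\|\chi_1\mathcal Pv_K\|_-+\|\Pi v_K\|_+\big).$$
The first term is at most $\tau^N\mathcal S$, by (4.1), item 5 and (3.4).

For the second term, note that $f_K^M$ is a Gaussian in $t$. Since $\partial_t^2\varphi\le\mu+2$,
$$|f_K^M(t\pm is,x)|\le e^{\tau(\mu+2)s^2/2}f_K^M(t,x)\le e^{s\tau}f_K^M(t,x).$$
The bound on the gradient in item 5 extends to $t\pm is$ with the same factor, up to a power of $\tau$. Therefore
$$\|\Pi v_K\|_{H^1}\le e^{-4s\tau}\sum_\pm\|v_K(\cdot\pm is,\cdot)\|_{H^1}\le\tau^Ne^{-3s\tau}\|e^{s|D_t|}W\|_{H^1}.$$
With (3.4), this proves the bound on $\mathcal N(K)$. Thus $\sup_{\mathcal K}\mathcal N\le\tau^N\mathcal S$.

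Finally, let $z_*\in B_r$ and $K_*=\tau\nabla\varphi(z_*)$. The density $f_{K_*}$ attains its maximum at $z_*$, so $K_*\in\mathcal K$ by items 2 and 5. Since $\nabla\varphi$ is bounded on $B_{2r}$, we have $f_{K_*}^M\ge c$ on $B(z_*,1/\tau)$. Hence
$$\|W\|_{L^2(B(z_*,1/\tau))}\le C\mathcal N(K_*)\le\tau^N\mathcal S .$$
Covering $B_r$ by $C\tau^m$ such balls proves Proposition 2.1. ∎

## 5. Optimal time and the inverse problem

### 5.1. Proof of Theorem 1.3

Let $\mathcal T(x)$ be the supremum of the $T'\in[0,T]$ such that $(-T',T')\times\{x\}$ does not meet $\operatorname{supp}u$.

Fix $\kappa<1$, and a chart from Lemma 2.2 with $\delta\le\delta(n,\kappa)$. We claim that, for $x,y$ in the concentric ball of one third the radius,
$$\mathcal T(y)\ge\mathcal T(x)-|x-y|/\kappa.\tag{5.1}$$

Let $|t_0|+|x-y|/\kappa<\mathcal T(x)$. For small $\varepsilon>0$, put
$$\theta(t)=|x-y|+2\varepsilon-\kappa\sqrt{(t-t_0)^2+\varepsilon^2},$$
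$$F_\sigma=\{(t,x'):\theta(t)\ge0,\ |x'-x|\le\sigma\theta(t)\},\qquad0\le\sigma\le1.$$
These compact sets lie in the chart and increase with $\sigma$. The set $F_0$ does not meet $\operatorname{supp}u$, and $F_1$ contains $(t_0,y)$.

Suppose that some $F_\sigma$ meets $\operatorname{supp}u$, and take the least such $\sigma$. At a point of contact we have $x'\ne x$. Theorem 1.5 applies there with $S=\sigma\theta(t)-|x'-x|$, which is a contradiction. This proves (5.1).

Now let $x_0\in\omega$ and $x\in X$ be regular. A shortest path between them consists of regular points, by (A1). Cover it by finitely many of the above balls and apply (5.1) along a fine subdivision. This gives
$$\mathcal T(x)\ge T-(1+\delta)\,d(x_0,x)/\kappa.$$
Let $\delta\to0$ and $\kappa\to1$. Since regular points are dense and of full measure, the theorem follows. ∎

### 5.2. Proof of Theorem 1.1

Let $(\lambda_j,\omega_j)$ be the eigenvalues and real orthonormal eigenfunctions of $-\Delta$. For $y\in X$ and a rapidly decreasing function $a$ on $[0,\infty)$, set
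$$a_y=\sum_ja(\lambda_j)\,\omega_j(y)\,\omega_j .$$
By (A4), this series converges in $L^2$. Moreover $\langle f,a_y\rangle$ is the value at $y$ of the continuous function $a(-\Delta)f$ when $a$ is real.

For an open set $V\subset X$ and $T>0$, let $\mathcal W(V,T)$ be the closed span of the $a_y$ with $y\in V$ and
$$a(\lambda)=\int\theta(t)\cos(t\sqrt\lambda)\,dt,\qquad\theta\in C_c^\infty(-T,T)\ \text{real}.$$

**Lemma 5.1.** *We have $\mathcal W(V,T)=L^2(\{d(\cdot,V)<T\})$.*

*Proof.* A function $f$ is orthogonal to $\mathcal W(V,T)$ if and only if the even solution $u=\cos(t\sqrt{-\Delta})f$ vanishes on $(-T,T)\times V$.

If $f=0$ on $\{d(\cdot,V)<T\}$, this holds by finite speed of propagation. Conversely, if it holds, we apply Theorem 1.3 to the mollifications of $u$ in time. This gives $f=u(0)=0$ on $\{d(\cdot,V)<T\}$. ∎

The heat kernel is analytic in $t>0$, and a measure is determined by its Laplace transform. So the data determine the measures
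$$\sum_j\omega_j(y)\omega_j(y')\,\delta_{\lambda_j},\qquad y,y'\in\omega .$$
Hence the map $a_y\mapsto a'_{\iota y}$, for $y\in\omega$, preserves inner products. By Lemma 5.1 with $T$ large, it extends to a unitary operator
$$U:L^2(X)\to L^2(X').$$
This operator intertwines the heat semigroups. Taking $a=\mathbf 1_{\{0\}}$ shows that the volumes agree and that $U1=1$.

For open $V\subset\omega$, the operator $U$ maps $\mathcal W(V,T)$ onto $\mathcal W(\iota V,T)$. Intersecting over the neighborhoods $V$ of $y\in\omega$, we see that it maps $L^2(\{d(y,\cdot)\le T\})$ onto $L^2(\{d'(\iota y,\cdot)\le T\})$ for every $T$. As multiplication operators, therefore,
$$U\,d(y,\cdot)\,U^{-1}=d'(\iota y,\cdot),\qquad y\in\omega.\tag{5.2}$$

The functions $d(y,\cdot)$, $y\in\omega$, separate the points of $X$. Indeed, suppose they agree at $x_1$ and $x_2$. Take $y\in\omega\setminus\{x_1\}$, and a point $y_1\in\omega\setminus\{y\}$ on a shortest path from $y$ to $x_1$. The segment from $y$ to $y_1$ then extends to shortest paths of equal length ending at $x_1$ and at $x_2$. Since shortest paths do not branch, $x_1=x_2$. The same holds in $X'$.

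By the Stone–Weierstrass theorem and (5.2), conjugation by $U$ is an isometric algebra isomorphism from $C(X)$ onto $C(X')$. It is thus induced by a homeomorphism $F:X\to X'$. By (5.2), $F$ extends $\iota$. Since $U1=1$, we have $Uf=f\circ F^{-1}$.

It follows that $F$ preserves the measure and the form $\mathcal E$. For $f,\chi\in H^1\cap C(X)$ we have
$$\int\chi|\nabla f|^2=\mathcal E(f,\chi f)-\tfrac12\mathcal E(f^2,\chi).$$
So $F$ preserves the length of gradients. By the formula for the distance in (A4), $F$ is an isometry. ∎

### 5.3. Proof of Corollary 1.2

Suppose that the statement fails for a sequence $\delta_i\to0$. By (A5), after passing to a subsequence, the two sequences of spaces converge to Alexandrov spaces $X,X'$ with $d_{GH}(X,X')\ge\varepsilon$.

Along a further subsequence, the maps $\iota_i$ converge to an isometry between the closed balls of radius $R$ that preserves their centers. It restricts to an isometry of the open balls. By (A5), it preserves the heat kernels for $0<t<1$. Theorem 1.1 then shows that $X$ and $X'$ are isometric, a contradiction. ∎

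## 6. Appendix

### 6.1. A few facts used in the text

**Alexandrov spaces.** Write $d_a=d(a,\cdot)$.

**(A1)** Regular points have full measure [BGP, OS]. A shortest path with regular endpoints consists of regular points [P1]. Shortest paths do not branch. Each $d_a$ is locally semiconcave along shortest paths in $X\setminus\{a\}$ [BGP].

**(A2)** Let $p$ be regular and $\varepsilon>0$. There are points $a_i,b_i$, $1\le i\le n$, and a neighborhood of $p$ on which all the angles $\angle a_iqb_i$ exceed $\pi-\varepsilon$. They can be chosen so that $x=(d_{a_1},\dots,d_{a_n})$ is a $(1+\varepsilon)$-bi-Lipschitz map of this neighborhood onto an open subset of $\mathbb R^n$ [BGP, Theorem 9.4].

**(A3)** Almost every point $q$ of this chart is regular and has unique shortest paths to all the $a_i,b_i$. Call such points *good*. At a good point, the first variation formula shows that $d_{a_i}$ and $d_{b_i}$ are differentiable, and that
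$$d(x,x+\xi)=g(x)(\xi,\xi)^{1/2}+o(|\xi|),\qquad g^{ij}=\cos\angle a_iqa_j .$$
In the chart, $\mathcal H^n=\gamma\,dx$ and $|\nabla f|^2=g^{ij}\partial_if\,\partial_jf$ [OS, KMS].

**(A4)** The Laplacian has discrete spectrum and continuous eigenfunctions, and $H_t(x,x)\le C_Xt^{-n/2}$ for $t\le1$. Moreover [KMS],
$$d(x,y)=\sup\{f(x)-f(y):f\in H^1\cap C(X),\ |\nabla f|\le1\}.$$
Waves propagate with speed at most $1$ [S].

**(A5)** The class of spaces in Corollary 1.2 is compact for Gromov–Hausdorff convergence, and $\mathcal H^n$ converges weakly along convergent sequences [BGP]. These are RCD spaces with uniform constants [P2, ZZ]. Hence their heat kernels converge along convergent sequences of points, for each $t>0$ [AHT].

**Log-concave densities.** There is $c_0=c_0(m)>0$ such that every log-concave probability density $f$ on $\mathbb R^m$, with barycenter $0$ and covariance $I$, satisfies
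$$c_0\mathbf 1_{\{|y|\le c_0\}}\le f(y)\le c_0^{-1}e^{-c_0|y|}.\tag{6.1}$$
The lower bound and the boundedness of $f$ are in [LV, Theorem 5.14]. The exponential decay follows from these, log-concavity and $\int f=1$.

**Hörmander's inequality** [H]. For every complex polynomial $q$ of degree at most $2$, every multi-index $\alpha$ and every $v\in C_c^\infty(B_2)$,
$$\|q^{(\alpha)}(D)v\|\le C(m)\|q(D)v\|.\tag{6.2}$$

### 6.2. Proofs of some intermediate results

#### 6.2.1. Proof of Lemma 2.2

Take the chart of (A2) with $\varepsilon$ small, translated so that $x(p)=0$. Then $|g-I|\le C\varepsilon$. Set
$$\Phi_0=-\sum_i(d_{a_i}+d_{b_i}).$$
The angle condition and (A3) give $|\nabla\Phi_0|\le C\varepsilon$.

Up to constants, the functions $\Phi_0\pm x^i$ are combinations of distance functions with nonpositive coefficients. By (A1), there is $\lambda>0$ with the following property. For every shortest path $\sigma:[0,h]\to X$ near $p$, of constant speed $l$, the functions
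$$\Phi_0(\sigma(t))+\lambda l^2t^2/2\pm\sigma^i(t)$$
are convex.

Let $\sigma$ join two good points $x$ and $y=x+h\xi$. Then $l\le2|\xi|$. Each $\sigma^i$ has one-sided derivatives, and their oscillation is at most
$$e=\nabla\Phi_0(y)\cdot\dot\sigma(h)-\nabla\Phi_0(x)\cdot\dot\sigma(0)+\lambda l^2h .$$
The mean value of $\dot\sigma$ is $\xi$. Hence $|\dot\sigma(0)-\xi|+|\dot\sigma(h)-\xi|\le Ce$.

Insert this in the definition of $e$ and absorb the error $C\varepsilon e$. With $\Phi_1=\Phi_0+2\lambda|x|^2$, we obtain
$$0\le e\le2\big(\nabla\Phi_1(y)-\nabla\Phi_1(x)\big)\cdot\xi.\tag{6.3}$$

Suppose in addition that the Lipschitz function $d$ is differentiable at $(x,y)$. The covector $\partial_yd$ has norm at most $1$ for $g(y)$. It takes the value $l$ on $\dot\sigma(h)$, a vector of norm $l$. Therefore
$$\partial_yd=g(y)\dot\sigma(h)/l,\qquad\text{and likewise}\qquad\partial_xd=-g(x)\dot\sigma(0)/l .$$

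Put $D_h(x)=d(x,x+h\xi)^2/(2h^2)$. These formulas give
$$\partial_cD_h=h^{-1}\big(g(y)(\dot\sigma(h),c)-g(x)(\dot\sigma(0),c)\big).$$
With (6.3), we get
$$\Big|\partial_cD_h(x)-\frac{(g(x+h\xi)-g(x))(\xi,c)}h\Big|\le C|c|\,\frac{(\nabla\Phi_1(x+h\xi)-\nabla\Phi_1(x))\cdot\xi}h .$$
By the theorems of Rademacher and Fubini, for almost every $\xi$ this holds at almost every $x$, for all small $h=1/j$.

As $h\to0$, (A3) shows that $D_h\to\frac12g(\xi,\xi)$ boundedly almost everywhere. In the sense of distributions, we obtain
$$\pm\big(\tfrac12\partial_cg(\xi,\xi)-\partial_\xi g(\xi,c)\big)\le C|c|\,\Phi_1''(\xi,\xi).$$
By continuity this holds for every $\xi$. It shows that $\Phi=C\Phi_1$ is convex and satisfies (1.1). On a small enough ball, $|\nabla\Phi|\le C\varepsilon$. ∎

#### 6.2.2. Proof of Lemma 2.3

We drop the index $K$, except in $z_K$, and write $\mathbb E$ for integration against $f$.

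By (6.1), $\log f$ oscillates by at most $C$ on $z_K+8E$. For $b\in8E$, it follows that
$$\varphi(z_K+b)+\varphi(z_K-b)-2\varphi(z_K)\le CM/\tau .$$
The left-hand side equals $2|b|^2+\mu(\nu\cdot b)^2$ plus $\Lambda$ times the same second difference of $\Phi$. This gives item 2. It also gives item 1, with $\ell$ the tangent function of $\Phi$ at $z_K$.

From $\int\nabla f=0$ we get $K=\tau\,\mathbb E\nabla\varphi$. Since $\varphi-\Lambda\Phi$ is quadratic, this proves item 4, as well as
$$M|\nabla\log f|\le\tau\big(C\mu|z-z_K|+2\Lambda\delta\big).\tag{6.4}$$

Integration by parts and the Cauchy–Schwarz inequality give the Cramér–Rao bound
$$\Sigma^{-1}b\cdot b\le\mathbb E(\partial_b\log f)^2=-\mathbb E\,\partial_b^2\log f .$$
For $b=e_0$ the right-hand side is at most $(\mu+2)\tau/M$. For any unit vector $b$, it is at most $C\mu^2\tau+8\Lambda^2\delta^2\tau^2$, by (6.4) and item 2. This proves item 3.

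By (6.1), the maximum of $f$ is comparable to $1/\det T$, and so lies between $1$ and $C\tau^m$. Again by (6.1), it is attained at a point $z_*$ with $|z_*-z_K|\le C\|T\|$. Since $\varphi''\ge2I$,
$$f^M(z)\le f^M(z_*)\,e^{-\tau|z-z_*|^2}.$$
Together with item 2 and (6.4), this gives item 5.

Finally, in the variable $y$, the density $f$ is centered, bounded below on $B_8$ and exponentially decaying, with constants depending only on $n$. For small $a$, this gives
$$1\le I_a=\mathbb Ee^{a\cdot y}\le1+C|a|^2 .$$
The tilted density obeys bounds of the same kind. So its barycenter is $O(|a|)$ and its covariance is comparable to $I$ in the variable $y$. This is item 6. ∎

#### 6.2.3. Proof of Lemma 3.3

Put $\Box=\operatorname{div}Q\nabla$ and $V=T^{-1}Q\nabla v$. The spectral assumption gives
$$\|V\|\le\lambda\|v\|,\qquad\|(\Box+Qk\cdot k)v\|\le\lambda\|v\|.\tag{6.5}$$
We use nothing else about $v$. So we may treat its real and imaginary parts separately, and we argue as if $v$ were real.

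The function $\theta(y)=\Theta(Ty)$ is convex, and is $1$-Lipschitz on $B_7$. Let $\theta_\sigma$ be its mollification at scale $\sigma$. We use a nonnegative kernel supported in $B_1$ and positive on $\overline{B_{1/2}}$. Set
$$\sigma=(\lambda\rho^2)^{-1/2}\le1,\qquad\Theta_\sigma(z)=\theta_\sigma(T^{-1}z).$$

**Step 1: a pointwise bound.** For $y\in B_2$, $b\in\mathbb R^m$ and $0<\varepsilon\le1$, we claim that
$$|\partial_b(\theta-\theta_\sigma)(y)|^2\le C\varepsilon^2|b|^2+C\varepsilon^{-2m}\sigma\,\theta''_{4\sigma}(y)(b,b).\tag{6.6}$$
By translation and scaling, we may assume that $y=0$, $\sigma=1$ and $|b|=1$, with $\theta$ convex and $1$-Lipschitz on $B_4$. Let
$$J=\int_{B_2}\theta''(b,b)\le C\theta_4''(0)(b,b).$$
Convexity gives $|\nabla\partial_b\theta|^2\le\theta''(b,b)\,\Delta\theta$ and $\int_{B_2}\Delta\theta\le C$. By Poincaré's inequality, with $a=\partial_b\theta_1(0)$,
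$$\int_{B_2}|\partial_b\theta-a|\le CJ^{1/2}.$$
Using convexity once more,
$$\partial_b\theta(0)\le\theta(b)-\theta(0)\le2\varepsilon+\frac1{|B_\varepsilon|}\int_{B_\varepsilon}\big(\theta(y+b)-\theta(y)\big)dy\le2\varepsilon+a+C\varepsilon^{-m}J^{1/2}.$$
The same argument with $-b$ completes the proof of (6.6).

**Step 2: a Rellich identity.** Let $\chi$ be a cut-off adapted to $E$, equal to $1$ on $2E$ and supported in $3E$. Put $Y=\chi Q\nabla\Theta_{4\sigma}$. Integration by parts gives
$$\int(\Box+Qk\cdot k)v\,\big(2Y\cdot\nabla v+v\operatorname{div}Y\big)=-2\int\big((Q\nabla v\cdot\nabla)Y\big)\cdot\nabla v+\frac12\int v^2\,\Box\operatorname{div}Y .$$
The first integrand on the right equals $\chi\,\theta''_{4\sigma}(V,V)+O(|V|^2)$. Since $\rho^{-2}=\lambda\sigma^2$, we also have
$$|Y\cdot\nabla v|\le C|V|,\qquad|\operatorname{div}Y|\le C\lambda\sigma,\qquad|\Box\operatorname{div}Y|\le C\lambda^2\sigma .$$
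With (6.5), we conclude that
$$\int_{2E}\theta_{4\sigma}''(V,V)\,dz\le C\lambda^2\|v\|^2 .$$
We now take $\varepsilon=\sigma^{1/(2m+2)}=(\lambda\rho^2)^{-\alpha}$ and $b=V(z)$ in (6.6). This gives
$$\|\nabla(\Theta-\Theta_\sigma)\cdot Q\nabla v\|_{L^2(2E)}\le C\varepsilon\lambda\|v\|.\tag{6.7}$$

**Step 3: conclusion.** Since $\Phi$ is convex and independent of $t$, we have $\Box\Theta\ge\frac12\Delta\Theta\ge0$. Let now $\chi$ be equal to $1$ on $E$ and supported in $2E$. Then
$$\frac12\int_E\Delta\Theta\,v^2\le\int\chi\,v^2\,\Box\Theta_\sigma-\int\nabla(\Theta-\Theta_\sigma)\cdot Q\big(v^2\nabla\chi+2\chi v\nabla v\big).$$
By (6.7), the right-hand side is at most $C(\lambda\sigma+\rho^{-2}+\varepsilon\lambda)\|v\|^2\le C\varepsilon\lambda\|v\|^2$. ∎
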